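\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\overline{\mathbb Q}}\newcommand{\Qtr}{\mathbb Q^{\mathrm{tr}}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bV}{\mathbf V}\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}
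\newcommand{\eps}{\varepsilon}\newcommand{\ess}{\mathrm{ess}}
\newcommand{\ord}{\mathrm{ord}}\newcommand{\triv}{\mathrm{triv}}

\title{Totally real points and Diophantine approximation\\ on projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On an arbitrary smooth projective variety over $\Q$, with a Riemannian distance, we
approximate a real point by totally real points, all of whose conjugates must be close
to it. We determine the exact exponent at almost every point and at almost every point
of a Zariski dense analytic submanifold. We also determine the essential exponent at
every algebraic point. The answer is the inverse of a maximal average order of
vanishing. In particular, the method of Faltings and W\"ustholz is optimal for totally
real points on every such variety.

\medskip\noindent
\textbf{Keywords:} Diophantine approximation, subspace theorem, totally real points,
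heights, flag varieties.
\end{abstract}

\section{Introduction}

In his memoir \cite{dS}, de Saxc\'e computes the exponent of rational approximation on
a flag variety with its Carnot--Carath\'eodory distance. He treats three kinds of
targets: random points, algebraic points, and random points of a submanifold. He ends
by asking what happens for a Riemannian distance, and which other varieties carry such
a theory.

A general variety has too few rational points for this. But by a theorem of
Moret-Bailly \cite{MB}, every open set of smooth real points contains complete sets of
conjugate totally real points. We show that both questions have a positive answer if
$\Q$ is replaced by the field $\Qtr$ of totally real numbers: every smooth projective
variety carries such a theory, with exact exponents. We do not settle the two questions
as they are posed, for rational points. Corollary~\ref{flag} compares the two problems.

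\medskip
\emph{Throughout, $X\subset\PP^N$ is a smooth, geometrically connected projective
variety over $\Q$, of dimension $n\geq1$ and degree $D$, with $X(\R)\neq\emptyset$. We
put $L=\mathcal O_X(1)$ and $R_k=H^0(X,kL)$. We fix a Riemannian distance $d$ on
$X(\C)$. The absolute height, with Euclidean norms at infinity, is $H=e^h$.}

\subsection{Main results}

For $x\in X(\R)$ and an algebraic point $v$, let $d^*(x,v)$ be the largest distance
from $x$ to a conjugate of $v$. For rational $v$ this is $d(x,v)$. The \emph{exponent}
of $x$ is
\[
\beta(x)=\inf\{\beta>0\ |\ \exists c>0:\ \forall v\in X(\Qtr),\
d^*(x,v)\geq cH(v)^{-\beta}\}.
\]
The \emph{essential exponent} $\beta_\ess(x)$ is defined in the same way, except that
the inequality is only required outside a proper Zariski closed subset, which may
depend on $\beta$.

For a $\Q$-subspace $V\subset R_k$ and a nonempty set $\Sigma\subset X(\R)$, put
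\[
w_x(V)=\sum_{j\geq1}\dim\{s\in V_\R\ |\ \ord_xs\geq j\},\qquad
\sigma(\Sigma)=\sup_{k\geq1}\ \sup_{0\neq V\subset R_k}\ \min_{x\in\Sigma}
\frac{w_x(V)}{k\dim V}.
\]
We write $\sigma(x)=\sigma(\{x\})$ and $\sigma(X)=\sigma(X(\R))$. A nonzero section of
$kL$ vanishes to order at most $kD$, so $0<\sigma(X)\leq\sigma(\Sigma)\leq D$.

\subsubsection*{Generic points}

\begin{theorem}[Almost sure exponent]\label{generic}
For almost every $x\in X(\R)$,
\[
\beta(x)=\beta_\ess(x)=\frac1{\sigma(X)}.
\]
More precisely, as $r\to0$, the infimum of $H(v)$ over the totally real points with all
conjugates in the ball $B(x,r)$ is $r^{-\sigma(X)+o(1)}$.
\end{theorem}

\subsubsection*{Algebraic points}

\begin{theorem}[Exponent of an algebraic point]\label{algebraic}
\begin{enumerate}
\item Every algebraic point $x\in X(\R)$ satisfies $\beta_\ess(x)=1/\sigma(x)$.
\item For every $\eps>0$ there is $k_0$ with the following property. If no nonzero
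element of $R_{k_0}$ vanishes at the algebraic point $x\in X(\R)$, then
$|\beta(x)-1/\sigma(X)|\leq\eps$.
\end{enumerate}
\end{theorem}

On a curve of any genus this gives $\beta(x)=2/D$ at every irrational algebraic point.

\subsubsection*{Submanifolds}

\begin{theorem}[Exponent of a submanifold]\label{manifold}
Let $\Sigma\subset X(\R)$ be a connected analytic submanifold whose Zariski closure is
defined over $\QQ$. Then $\beta_\ess(x)=1/\sigma(\Sigma)$ for almost every
$x\in\Sigma$. If $\Sigma$ is Zariski dense, the conclusions of Theorem~\ref{generic}
hold at almost every point of $\Sigma$.
\end{theorem}

\begin{corollary}[Flag varieties]\label{flag}
Let $X$ be a flag variety with a rational point, with the anticanonical height and a
Riemannian distance. The exponents of approximation by rational points and by totally
real points agree almost everywhere if and only if $X(\C)$ is a Hermitian symmetric
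space. In all other cases the second is almost everywhere strictly larger.
\end{corollary}

Outside the Hermitian case, therefore, a sharp Riemannian theorem for rational points
cannot come from an argument that applies equally to algebraic approximants of all
degrees. The usual combination of the subspace theorem and the product formula is such
an argument.

\subsection{A correspondence}

Shrinking a ball around $x$ defines a diagonal orbit in the space of lattices of each
$R_k$. Short vectors along these orbits are integral sections that are small on the
ball. The product formula turns them into upper bounds for $\beta_\ess(x)$. This half
of our theorems follows the method of Faltings--W\"ustholz \cite{FW} and
Evertse--Ferretti \cite{EF}. For $V=R_k$ and $k\to\infty$, the ratio defining
$\sigma(x)$ tends to the constant used by McKinnon and Roth \cite{MR}. The orbits
themselves are described by Schmidt \cite{Sch} and by Breuillard and de Saxc\'e
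\cite{BS}.

Our contribution is the converse: short vectors produce totally real points of optimal
height. There are two close antecedents. On curves, the Fekete--Szeg\H o theorem with
splitting conditions, due to Robinson and in general to Rumely \cite{Rum}, places all
conjugates in a given set. In any dimension, Balla\"y \cite{Bal} and Qu--Yin \cite{QY}
identify the essential minimum of a height with an asymptotic maximal slope. This
controls the conjugates only on average, and does not make them real.

We cut out a curve with $n-1$ short sections and choose a last section with all its
zeros on a real arc. In general a small part of the degree of the curve lies far from
the ball, and it must be moved to the arc. We bound the cost of this by a Poincar\'e
inequality that is uniform over all degenerations of $X$ (Lemma~\ref{poincare}). Three
other ideas are borrowed. The compactness of the real Jacobian is used as in
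\cite{MB,Rum}. An oscillating real section is rounded to an integral one as in
Robinson's method and in Smith \cite{Smi}. Lemma~\ref{orth} is modelled on the
orthogonality estimate of \cite{BDPP}.

For rational points, the local distribution on flag varieties is studied in \cite{HS}.
Sharp upper bounds are predicted by Vojta's conjecture, a case of which is invoked as a
theorem in the recent preprint \cite{TTT}. Nothing below depends on it.

\section{Diagonal orbits}

\emph{In Sections 2 to 4 a point $x\in X(\R)$ is fixed. We choose a lattice in each
$R_k$ and call its elements integral.}

\subsection{Filtered systems}

A \emph{system} $\bV$ of degree $k$ is a nonzero $\Q$-subspace $V\subset R_k$ with a
filtration $V_\R=\cF^0\supset\cF^1\supset\cdots$, such that the elements of $\cF^j$
vanish to order at least $j$ at $x$. We write $V^\ord$ for the largest such filtration
and $V^\triv$ for the one with $\cF^1=0$. Choose an adapted basis $(s_a)$, with weights
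$j_a$, and put
\[
\Bigl\|\sum c_as_a\Bigr\|_t=\max_a|c_a|e^{-tj_a}\qquad(t\geq0).
\]
Another adapted basis gives norms that are equivalent uniformly in $t$.

\begin{definition}
A system of degree $k$ is \emph{$\lambda$-short} if, for every $\lambda'<\lambda$ and
all large $t$, the space $V$ is spanned by integral sections with
$\|s\|_t\leq e^{-kt\lambda'}$.
\end{definition}

This does not depend on the lattices, and it is preserved when the filtration is
enlarged. Every system is $0$-short. The product $\bV_1\bV_2$ is the space $V_1V_2$,
filtered by $\sum_{a+b=j}\cF_1^a\cF_2^b$. The norms are submultiplicative up to a
constant. So if $\bV_i$ has degree $k_i$ and is $\lambda_i$-short, the product is
$\frac{k_1\lambda_1+k_2\lambda_2}{k_1+k_2}$-short.

\subsection{The subspace theorem}

Let $\rho_1(t)\leq\rho_2(t)\leq\cdots$ be the successive minima of a lattice for a
family of norms indexed by $t$. We say that the family is \emph{regular} if
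$\rho_i(t)=e^{-t\mu_i+o(t)}$ for constants $\mu_i$, and if, whenever
$\mu_i>\mu_{i+1}$, the span of the first $i$ minimal vectors is constant for large $t$.

\begin{theorem}[Schmidt; Breuillard--de Saxc\'e]\label{subspace}
Let $(a_t)$ be a diagonal one-parameter subgroup of $\mathrm{GL}_r(\R)$. Let $\phi$ be
an analytic map from a connected manifold to $\mathrm{GL}_r(\R)$, whose image has
Zariski closure defined over $\QQ$. Then for almost every $y$ the family of norms
$s\mapsto\|a_t\phi(y)s\|$ on $\Z^r$ is regular.
\end{theorem}

This is the strong parametric subspace theorem of \cite{BS}; see also
\cite[\S7.4]{dS}. For constant $\phi$ it follows from \cite{Sch}, as explained in
\cite[\S5.1]{dS}. We call the point $x$ \emph{regular} if the norms of $R_k^\ord$ form
a regular family for every $k$.

\begin{corollary}[Regular points]\label{regular}
Algebraic points are regular. If $\Sigma$ is as in Theorem~\ref{manifold}, almost every
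$x\in\Sigma$ is regular and satisfies $\sigma(x)=\sigma(\Sigma)$.
\end{corollary}

\begin{proof}
The first assertion is the case where $\Sigma$ is a point. Locally on $X$, choose
\'etale coordinates and a trivialization of $L$, both over $\Q$. The linear forms
$s\mapsto\partial^\alpha s(x)$ on $R_k$ are then regular functions of $x$ defined over
$\Q$, and $\|s\|_t\asymp\max_{|\alpha|\leq kD}e^{-t|\alpha|}|\partial^\alpha s(x)|$.

Going through the $\alpha$ by increasing order, extract from these forms a basis at the
generic point of the Zariski closure of $\Sigma$. Outside a proper algebraic subset it
remains a basis, and each $\partial^\alpha$ is a combination of basis forms of order at
most $|\alpha|$. Theorem~\ref{subspace} applies to the matrix of this basis, on each
connected component of the remaining part of $\Sigma$.

Finally, each function $x\mapsto w_x(V)$ is Zariski upper semicontinuous, so it takes
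its minimum on $\Sigma$ almost everywhere. There are countably many $V$.
\end{proof}

For regular $x$, let $R_k(\lambda)$ be the eventual span of the minimal vectors of
$R_k^\ord$ with $\mu_i\geq k\lambda$.

\begin{lemma}\label{HN}
Let $x$ be regular.
\begin{enumerate}
\item If $R_k(\lambda)\neq0$, then $R_k(\lambda)^\ord$ is $\lambda$-short. Every
$\lambda$-short system of degree $k$ is contained in $R_k(\lambda)$.
\item The space $R_k(\lambda)$ is the largest of the $\Q$-subspaces $V\subset R_k$ that
maximize $w_x(V)-k\lambda\dim V$.
\item Let $0<\lambda<\sigma(x)$. The spaces $R_k(\lambda)$ form a graded algebra. For
all large $k$, the space $R_k(\lambda)$ contains $sR_1$ for some $s\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For some $c>0$ and all large $t$, every integral section outside $R_k(\lambda)$ has
norm at least $e^{-t(k\lambda-c)}$. This gives (1).

The integral sections of $V$ have covolume $\asymp e^{-tw_x(V)}$. Minkowski's second
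theorem gives $w_x(V)\leq\mu_1+\dots+\mu_{\dim V}$, with equality for $V=R_k(\lambda)$.
So this space is a maximizer. For any maximizer $V$ equality holds and
$\mu_{\dim V}\geq k\lambda$. Its successive minima are then at most
$e^{-tk\lambda+o(t)}$, and (2) follows from (1).

The algebra property follows from (1). By (2), $R_l(\lambda')\neq0$ for some $l$ and
some $\lambda'>\lambda$. Then $R_l(\lambda')^aR_1^b\subset R_{al+b}(\lambda)$ for
$1\leq b\leq l$ and $a$ large, which proves (3).
\end{proof}

\subsection{The product formula}

For a proper Zariski closed subset $Z$ of the $\Q$-variety $X$, put
\[
h_Z(x,t)=\inf\{h(v)\ |\ v\in X(\Qtr)\setminus Z,\ d^*(x,v)\leq e^{-t}\}.
\]

\begin{lemma}[Lower bound for the height]\label{lower}
If $Z$ is the base locus of a $\lambda$-short system, then
$\liminf_{t\to\infty}h_Z(x,t)/t\geq\lambda$.
\end{lemma}

\begin{proof}
Let $\lambda'<\lambda$, let $t$ be large, and let $v\notin Z$ satisfy
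$d^*(x,v)\leq e^{-t}$. Some integral $s\in V$ with $\|s\|_t\leq e^{-kt\lambda'}$ does
not vanish at $v$. Its Fubini--Study norm at each conjugate of $v$ is $O(\|s\|_t)$. The
product formula gives $0\leq kh(v)-kt\lambda'+O(1)$, with a constant independent of $v$
and $t$.
\end{proof}

The next two sections prove the matching bound.

\begin{theorem}[Upper bound for the height]\label{upper}
If $x$ is regular, then $\limsup_{t\to\infty}h_Z(x,t)/t\leq\sigma(x)$ for every $Z$.
\end{theorem}

\section{A correspondence}

\subsection{Models}

Let $\tau$ be the coordinate on $\PP^1$. A \emph{model} consists of a birational
morphism $Y\to X$ of smooth projective $\Q$-varieties and a birational morphism
$\cY\to Y\times\PP^1$ of smooth projective real varieties. We require the latter to be
an isomorphism over $\tau\neq0$, and $\cY$ to dominate the blow-up of $X\times\PP^1$ at
$(x,0)$. We also require the fibre
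\[
F=\{\tau=0\}=\sum_ib_iY_i
\]
to have simple normal crossings over $\C$. Let $Y_0$ be the component coming from the
exceptional divisor of the blow-up. If $z_1,\dots,z_n$ are local coordinates centred at
$x$, then $\tau,z_1/\tau,\dots,z_n/\tau$ are coordinates at a general point of $Y_0$.
We denote a divisor and its pull-backs by the same letter.

To a system $\bV$ of degree $k$ we attach the space
\[
\widetilde\bV=\bigoplus_{j\geq0}\tau^{-j}\cF^j
\subset H^0\bigl((X\times\PP^1)_\R,\,k(L+DF)\bigr).
\]
On a suitable model the moving parts of $V$ and $\widetilde\bV$ have no base points. We
call them $kM$ and $k\cM$. Thus $M$ and $\cM$ are nef $\Q$-divisors, on $Y$ and $\cY$
respectively, and
\begin{equation}\label{vertical}
\cM=M+U,\qquad 0\leq U\leq DF.
\end{equation}
Over $\tau\neq\infty$, the bundle $k\cM$ is generated by the sections
$e_a=\tau^{-j_a}s_a$. The divisor of $\bV_1\bV_2$ is $(k_1\cM_1+k_2\cM_2)/(k_1+k_2)$,
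and that of $R_1^\triv$ is $L$.

For a real function $g$ on the set of components, put $[g]=\sum g_ib_iY_i$. A product
$\Xi$ of $n$ divisors defines a signed measure on this set:
\[
\Xi(i)=b_iY_i\cdot\Xi,\qquad \int g\,\Xi=[g]\cdot\Xi.
\]
It is positive if the divisors are nef, and $\cM^n$ has total mass $M^n$. A product
$\Theta$ of $n-1$ nef divisors defines a Dirichlet form. Indeed, since $F\cdot Y_i=0$,
\begin{equation}\label{dirichlet}
\cE_\Theta(g,g'):=-[g]\cdot[g']\cdot\Theta=\sum_{i<j}c_{ij}(g_i-g_j)(g'_i-g'_j),
\qquad c_{ij}=b_ib_jY_iY_j\Theta\geq0.
\end{equation}
We say that the system is \emph{large} if $\cM^n(0)>0$. We call the index $i$
\emph{active} if the curve class $Y_i\cdot\cM^{n-1}$ is not numerically zero.

\begin{lemma}[The limit curve]\label{limit}
Let $\bV$ be large. There are real linear combinations $\phi_1,\dots,\phi_{n-1}$ of the
$e_a$ whose zero locus $\cC_0$ in $F$ has the following properties.
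\begin{enumerate}
\item It is a connected curve, and each of its components lies in exactly one $Y_i$.
The components in $Y_i$ are numerically positive multiples of $Y_i\cdot\cM^{n-1}$.
Exactly one component lies in $Y_0$.
\item The $\phi_j$ vanish transversally on $Y_0$ at a real point $p$, which lies on no
other $Y_i$ and at which $\tau,z_1/\tau,\dots,z_n/\tau$ are coordinates.
\end{enumerate}
Moreover, for $\Theta=\cM^{n-1}$, the edges with $c_{ij}>0$ form a connected graph on
the active indices.
\end{lemma}

\begin{proof}
Take the $\phi_j$ general, and consider the image of $Y_i$ under the morphism $(e_a)$.
If it has dimension $n$, as it does for $i=0$, then $\cC_0\cap Y_i$ is irreducible by
Bertini's theorem. If it has dimension $n-1$, the components of $\cC_0\cap Y_i$ are
general fibres of the Stein factorization, so they are numerically equivalent.
Otherwise $\cC_0\cap Y_i$ is empty.

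The zero scheme of the $\phi_j$ in $\cY$ is a complete intersection that meets $F$
properly, so it is flat over $\PP^1$ near $\tau=0$. Its fibres over $\tau\neq0,\infty$
are connected because $M^n>0$ \cite[Theorem~2.1]{FL}. Hence $\cC_0$ is connected. It
meets $Y_i\cap Y_j$ exactly when $c_{ij}>0$, so the graph is connected too.

Finally, $(e_a)$ is an immersion on $Y_0$ at a general real point. The real choices
satisfying (2) therefore contain a nonempty open set, and hence contain general ones.
\end{proof}

By connectedness, the Dirichlet problem on this graph can be solved. For every positive
measure $\nu$ on the active indices there is a function $g\geq0$ with
\begin{equation}\label{green}
g_0=0,\qquad ([g]\cM^{n-1})(i)=-\nu(i)\quad\text{for all }i\neq0.
\end{equation}

\subsection{Oscillating sections on a curve}

\begin{lemma}\label{oscillate}
Let $C$ be a smooth, geometrically connected projective real curve, and $M$ a real line
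bundle of degree $\delta>0$. Let $\zeta$ be a real coordinate that identifies an open
subset of $C(\C)$ with the disc $|\zeta|<4$. For arbitrarily large $m$ there is a real
section of $mM$ whose zeros are $m\delta$ distinct points of $[-1,1]$, with the
following property. There are points $y_0<\dots<y_{m\delta}$ of $[-2,2]$, interlacing
the zeros, at which the monic polynomial $\Pi(\zeta)$ with these zeros satisfies
$|\Pi|\geq6^{-m\delta}$.
\end{lemma}

\begin{proof}
Put $I=(-1,-\frac12)$. We claim that for some $r\geq1$ there is a compact set of
$r$-tuples of distinct points of $I$ whose sums cover a connected component of
$\mathrm{Pic}^r(C)(\R)$.

This is clear in genus $0$. In genus $\mathsf g>0$, the sum map is \'etale on a nonempty
open set $O\subset I^{\mathsf g}$. The identity component of the real Jacobian is a
compact connected group. So for some $l\geq3$, the sum map sends $O^l$ onto a
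component, and it is a submersion. Given two of the coordinates, one of the $l$ blocks
contains neither. They can therefore be moved freely inside a fibre, by compensating in
that block. Thus every fibre contains a tuple of distinct points. Submersions are open,
so a compact set of such tuples suffices. This proves the claim.

Let $m$ be divisible by the number of components of the real Jacobian, and put
$q=m\delta-r$. The class of $mM-\sum_{j=1}^q(j/q)$ lies in the above component. This
gives a section that vanishes at the points $j/q$ and at $r$ points of $I$.

For the $y_i$ take the point $-2$, the midpoints of consecutive zeros in $I$, and the
points $(j+\frac12)/q$ with $0\leq j\leq q$. At the points of the first two kinds,
$|\Pi|\gg2^{-q}$. At the others,
$|\Pi|\gg q^{-q}2^{-q}(q-2)!\gg q^{-2}(2e)^{-q}$. The implied constants do not depend
on $m$, and $2e<6$.
\end{proof}

\subsection{From short vectors to totally real points}

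\begin{proposition}[Lattice--point correspondence]\label{correspondence}
Let $\bV$ be a large $\lambda$-short system. Let $G=[g]$, where $g\geq0$ and $g_0=0$,
and suppose that
\begin{equation}\label{sweep}
\bigl((\cM+G)\cM^{n-1}\bigr)(i)\leq0\qquad\text{for all }i\neq0.
\end{equation}
Then for every $Z$,
\begin{equation}\label{bound}
\limsup_{t\to\infty}\frac{h_Z(x,t)}t\leq
\frac{L\cdot(\cM-\lambda F)^n+G\cdot L\cdot\cM^{n-1}}{M^n}.
\end{equation}
\end{proposition}

\begin{proof}
We multiply $M,\cM,G$ and $\lambda$ by the degree of $\bV$. This does not change
\eqref{bound}, and $M$, $\cM$ are now line bundles. After a small perturbation of $g$,
using \eqref{green}, we may assume that $g$ is rational and that \eqref{sweep} is strict
at the active indices $i\neq0$.

Fix $\lambda'<\lambda$, and take $\phi_j$, $\cC_0$ and $p$ from Lemma~\ref{limit}. Put
$\tau=e^{-t}$, with $t$ large, and identify the fibre $\cY_\tau$ with $Y$. The metric
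\[
|s|_\tau=|s|\Big/\Bigl(\sum_a|e_a|^2\Bigr)^{1/2}
\]
on $M$ is the restriction of a smooth semipositive metric on $\cM$. It satisfies
$|s|_\tau\ll\|s\|_t$ for $s\in V_\R$. Put
$\gamma=-\sum g_ib_i\log|1_{Y_i}|$, where the canonical sections $1_{Y_i}$ have norm at
most $1$ for some smooth metrics. Then $\gamma\geq0$, and $|\cdot|_\tau e^{-\gamma}$ is
the restriction of a smooth metric on $\cM+G$. Below, $K$ denotes various constants that
are independent of $t$ and of the integer $m$.

\smallskip\noindent\emph{Step 1: the curve.}
The space $V$ has a basis of integral sections of norm $o(e^{-t\lambda'})$. By rounding
in this basis we find integral $f_1,\dots,f_{n-1}\in V$ such that the coordinates of
$e^{t\lambda'}f_j$ in the basis $(e_a)$ tend to those of $\phi_j$.

Adding bounded integral combinations of the same basis, we can keep $(f_j)$ outside any
fixed hypersurface in the space of $(n-1)$-tuples. By Bertini's theorem we may thus
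assume that the successive intersections of the $f_j$ in $Y$ are smooth, geometrically
irreducible and of the expected dimension. We may also assume that the curve
\[
C=C_t=\{f_1=\dots=f_{n-1}=0\}
\]
is not contained in the preimage of $Z$. This curve is defined over $\Q$, and $M$ has
degree $\delta=M^n$ on it.

As $t\to\infty$, the curves $C_t\subset\cY_\tau$ eventually lie in any given
neighbourhood of $\cC_0$. By continuity of proper intersections, they converge as
cycles to the cycle $F\cdot\phi_1\cdots\phi_{n-1}$. By the implicit function theorem,
there are a fixed neighbourhood of $p$ and a fixed real coordinate $\zeta$, vanishing at
$p$, that identifies the part of $C_t$ in this neighbourhood with the disc $|\zeta|<4$.
The image of this disc in $X$ lies within distance $K\tau$ of $x$. Fix a real frame
$\omega$ of $\cM$ near $p$.

\smallskip\noindent\emph{Step 2: a maximum principle.}
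We claim that every section $\theta$ of $mM$ on $C_t$ satisfies
\begin{equation}\label{BW}
|\theta|_\tau\leq K^me^{m\gamma}\max_{|\zeta|\leq1}|\theta/\omega^m|
\qquad\text{on }C_t(\C).
\end{equation}
The local hypersurface $\Delta=\{\zeta=0\}$ is a closed divisor in a thin neighbourhood
of $\cC_0$, and it meets $\cC_0$ only at $p$. By \eqref{sweep} and Lemma~\ref{limit},
the divisor $a\Delta-\cM-G$ has positive degree on every component of $\cC_0$ when $a$
is large. It is thus ample on $\cC_0$. So it has a metric of positive curvature on a
neighbourhood of $\cC_0$; see the proof of \cite[Proposition~3.3]{DP}, which is local
along the subvariety.

It follows that $\cM+G$ has a metric of negative curvature on this neighbourhood, away
from $\Delta$. On a smaller neighbourhood, and outside $\{|\zeta|<1\}$, this metric is
comparable to any smooth one. The logarithm of the norm of $\theta$ for this metric is
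subharmonic on $C_t\setminus\Delta$. The maximum principle gives \eqref{BW}.

\smallskip\noindent\emph{Step 3: a real section.}
Now fix $t$. Let $\theta$ be given by Lemma~\ref{oscillate}, normalized so that the
maximum in \eqref{BW} is $1$. On the disc write $\theta=\Pi\xi\omega^m$. The function
$\xi$ is holomorphic, has no zeros, and is real on the real axis.

We have $|\Pi|\geq1$ for $|\zeta|\geq2$, and $\gamma$ is bounded near $p$. So \eqref{BW}
gives $|\xi|\leq K^m$ on the whole disc. Also $|\xi|\geq2^{-m\delta}$ at some point with
$|\zeta|\leq1$. Harnack's inequality for $m\log K-\log|\xi|$ gives $|\xi|\geq K^{-m}$ on
$|\zeta|\leq2$. Hence $\theta/\omega^m$ alternates in sign at the points $y_i$, and has
absolute value at least $K^{-m}$ there.

\smallskip\noindent\emph{Step 4: an integral section.}
Fix a projective model of $Y$ over $\Z$, independent of $t$. We choose it so that $L$
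extends as the pull-back of $\mathcal O(1)$, and $M$ extends to a line bundle generated
by the integral sections of $V$.

Since $V$ generates $M$, the section ring of $M|_C$ is a finite module over
$\operatorname{Sym}V$. So $H^0(C,mM)=V^{m-m_0}H^0(C,m_0M)$ for some $m_0$ and all
$m\geq m_0$. This space therefore has a basis of sections that are integral on the
closure of $C$ and have pointwise norm $O_t(e^{-mt\lambda'})$.

Round $(K_1e^{-t\lambda'})^m\theta$ in this basis, where $K_1$ is a large constant
independent of $t$. The error is $O_t(me^{-mt\lambda'})$. For large $m$ we obtain an
integral section $s$ that still alternates in sign at the $y_i$, and that satisfies
\begin{equation}\label{size}
\log|s|_\tau\leq m(K-t\lambda'+\gamma).
\end{equation}
This section has $m\delta$ distinct zeros in $[-2,2]$, and therefore no others. Its
divisor is defined over $\Q$. So its zeros map to totally real points of $X$, all of
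whose conjugates lie within $Ke^{-t}$ of $x$.

\smallskip\noindent\emph{Step 5: the height.}
Let $\bar L$ carry the Fubini--Study metric and $\bar M_\tau$ the metric
$|\cdot|_\tau$. For a $j$-dimensional cycle $W$ on $Y$, write
$(\bar L\bar M_\tau^j\,|\,W)$ for the arithmetic intersection number on its closure.
Let $f$ be an integral section of $lM$ that is nonzero on a subvariety $W$. Then
\[
(\bar L\bar M_\tau^{j-1}\,|\operatorname{div}f|_W)\leq
l\,(\bar L\bar M_\tau^j\,|\,W)
+\int_{W(\C)}\log|f|_\tau\;c_1(\bar L)c_1(\bar M_\tau)^{j-1}.
\]
This is the induction formula for heights \cite[\S3.2]{BGS}; we have dropped the
vertical components, whose contribution is nonnegative. We apply it successively to
$f_1,\dots,f_{n-1}$, which satisfy $\log|f_j|_\tau\leq K-t\lambda'$, and then to $s$.
With \eqref{size} this gives
\begin{equation}\label{sum}
\frac1m\sum_{s(v)=0}h(v)\leq(\bar L\bar M_\tau^n\,|\,Y)-nt\lambda'\,LM^{n-1}
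+\int_{C_t}\gamma\,c_1(\bar L)+K.
\end{equation}

On $\cY_\tau$ the function $\gamma/t$ is uniformly bounded, because $G$ is at most a
multiple of $F$. Near a point of $F$ that lies only on $Y_i$, it tends uniformly to
$g_i$. No component of the limit cycle of the $C_t$ lies in two of the $Y_i$. Hence
\[
\int_{C_t}\gamma\,c_1(\bar L)=t\,GL\cM^{n-1}+o(t).
\]
The function $\log(|\cdot|_1/|\cdot|_\tau)$ has the same form as $\gamma$, up to a
bounded term, with the divisor $U=\cM-M$ in place of $G$. The same argument for the
cycles $\cY_\tau\to F$, and the formula for a change of metric, give
\begin{align*}
(\bar L\bar M_\tau^n\,|\,Y)-(\bar L\bar M_1^n\,|\,Y)
&=\sum_{j=0}^{n-1}\int_{\cY_\tau}\log\frac{|\cdot|_1}{|\cdot|_\tau}\;
c_1(\bar L)c_1(\bar M_\tau)^jc_1(\bar M_1)^{n-1-j}\\
&=t\sum_{j=0}^{n-1}UL\cM^jM^{n-1-j}+o(t)=t\,L\cM^n+o(t).
\end{align*}
In the last equality we used $LM^n=0$ on $\cY$. The right side of \eqref{sum} is
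therefore
\[
t\bigl(L(\cM-\lambda'F)^n+GL\cM^{n-1}\bigr)+o(t).
\]
The sum in \eqref{sum} has $mM^n$ nonnegative terms, and only $O_t(1)$ of the points lie
above $Z$. Letting $m\to\infty$, we bound $M^nh_Z(x,t-\log K)$ by the last display. Now
let $t\to\infty$, and then $\lambda'\to\lambda$.
\end{proof}

\section{Geometry of the models}

\emph{In this section $x$ is regular, $0<\lambda<\sigma(x)$, and $V_k=R_k(\lambda)$.}

\medskip
We look for a system for which the first term of \eqref{bound} is close to $\sigma(x)$
and the second is close to $0$.

\subsection{Volumes}

We use Fujita approximation in the following form \cite{KK,LM}.

\begin{theorem}[Kaveh--Khovanskii; Lazarsfeld--Musta\c t\u a]\label{fujita}
Let $(W_k)$ be a graded subalgebra of the section ring of a line bundle on a projective
variety of dimension $r$. Suppose that $W_k$ defines a birational map onto its image for
all large $k$. Let $[W_k]^r$ be the self-intersection of its moving part. Then
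$r!\dim W_k/k^r$ and $[W_k]^r/k^r$ converge to the same positive limit.
\end{theorem}

For the divisor $\cM$ of a system, put
\[
P(\cM)=(\cM-\lambda F)^{n+1}=\cM^{n+1}-(n+1)\lambda M^n.
\]
The divisors $L$, $F$ and $\cM$ are nef, and their differences from $L+DF$ are
effective. So every top intersection number formed with them lies in $[0,(n+1)D^2]$.

By Lemma~\ref{HN}(3), Theorem~\ref{fujita} applies to the spaces $V_k$. It also applies
to the spaces $\widetilde{V_k^\ord}$, which contain $sR_1$ and $\tau^{-1}s\ell$ for
every real linear form $\ell$ vanishing at $x$. The latter spaces have dimension
$\dim V_k+w_x(V_k)$. Hence the limits
\[
\upsilon=\lim_k\frac{n!\dim V_k}{k^n}>0,\qquad
\Psi=\lim_k\frac{(n+1)!}{k^{n+1}}\bigl(w_x(V_k)-k\lambda\dim V_k\bigr)
\]
exist. Let $A_k$ and $\cA_k$ be the divisors of the system $\bA_k=V_k^\ord R_1^\triv$.
The last factor changes intersection numbers by $O(1/k)$, so
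\begin{equation}\label{convergence}
A_k^n\to\upsilon,\qquad P(\cA_k)\to\Psi.
\end{equation}

\begin{lemma}[Orthogonality]\label{orth}
Let $\bV$ be a system such that $V$ and $\widetilde\bV$ define birational maps. Then
$P(\cM)\leq\Psi$, and
\[
L(\cM-\lambda F)^n\leq\bigl(\lambda+(n+1)(\sigma(x)-\lambda)\bigr)M^n
+K\sqrt{\Psi-P(\cM)},
\]
where $K$ depends only on $n$ and $D$.
\end{lemma}

\begin{proof}
Let $k$ be the degree of $\bV$. We have
$\dim\widetilde\bV^m\leq\dim V^m+w_x(V^m)$. Theorem~\ref{fujita}, applied to the powers
of $V$ and $\widetilde\bV$, gives
\[
P(\cM)\leq\liminf_m\frac{(n+1)!}{(km)^{n+1}}\bigl(w_x(V^m)-km\lambda\dim V^m\bigr).
\]
The right side is at most $\Psi$ by Lemma~\ref{HN}(2). By the definition of $\sigma(x)$
it is also at most $(n+1)(\sigma(x)-\lambda)M^n$.

The first bound also applies to the systems $\bV^a(R_1^\triv)^b$ with $a\geq1$. So the
polynomial $\varphi(y)=P((1-y)\cM+yL)$ is at most $\Psi$ on $[0,1]$. Its coefficients
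are bounded in terms of $n$ and $D$. Taylor's formula then gives
\[
(n+1)(L-\cM)(\cM-\lambda F)^n=\varphi'(0)\leq K\sqrt{\Psi-\varphi(0)}.
\]
To conclude, note that $\cM(\cM-\lambda F)^n=P(\cM)+\lambda M^n$, and use the second
bound.
\end{proof}

\subsection{A Poincar\'e inequality}

The graphs of our models become arbitrarily complicated. A measure of small mass could
then have a large potential \eqref{green}. The next lemma excludes this.

\begin{lemma}[Uniform Poincar\'e inequality]\label{poincare}
Let $\cA$ be the divisor of a large system, on a model $\cY_1$, and let $0<\eps<1$.
There is a constant $K=K(\cA,\eps)$ with the following property. Let $\cY$ be a model
that dominates $\cY_1$ and has the same $Y$. Let $\cM=\cA+[u]$, where $0\leq u\leq D$,
and suppose that $\cM-\eps\cA$ is nef. Then
\[
\int g^2\,\cM^n\leq K\,\cE_{\cM^{n-1}}(g,g)\qquad\text{whenever }g_0=0.
\]
\end{lemma}

\begin{proof}
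Put $I_j=\int g^2\,\cM^j\cA^{n-j}$ and $\cE=\cE_{\cM^{n-1}}(g,g)$. Let $\Theta$ be any
monomial of degree $n-1$ in $\cM$ and $\cA$. Comparing the coefficients $c_{ij}$ in
\eqref{dirichlet}, we get $\cE_\Theta(g,g)\leq\eps^{1-n}\cE$.

We first bound $I_0$. On $\cY_1$, the measure $\cA^n$ is carried by a finite connected
graph that contains the index $0$, by Lemma~\ref{limit}. So
$I_0\leq K\cE_{\cA^{n-1}}(g,g)$ on that model. For $\pi:\cY\to\cY_1$, the measure
$\cA^n$ vanishes on the exceptional components. Moreover $[g]$ is the sum of
$\pi^*\pi_*[g]$ and an exceptional divisor, and these two are orthogonal for
$\cE_{\cA^{n-1}}$. The same inequality therefore holds on $\cY$, with the same constant.

Now let $1\leq j\leq n$, and put $\Theta=\cM^{j-1}\cA^{n-j}$ and $\psi=2D-u$. Thus
$D\leq\psi\leq2D$. For two indices $a,b$, the inequality of arithmetic and geometric
means gives
\[
(\psi_a-\psi_b)\Bigl(\frac{g_a^2}{\psi_a}-\frac{g_b^2}{\psi_b}\Bigr)\leq(g_a-g_b)^2.
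\]
Since $[\psi]=2DF-(\cM-\cA)$, it follows that
\[
\cE_\Theta(g,g)\geq\cE_\Theta(\psi,g^2/\psi)=\int\frac{g^2}\psi\,(\cM-\cA)\Theta
\geq\frac{I_j}{2D}-\frac{I_{j-1}}D.
\]
So $I_j\leq2I_{j-1}+2D\eps^{1-n}\cE$, and the lemma follows by induction.
\end{proof}

\subsection{Proof of Theorem~\ref{upper}}

Fix a large $k$. Write $\bA=\bA_k$, $\cA=\cA_k$, $M=A_k$ and $W=V_kR_1$. The system
$\bA$ is $\lambda_k$-short, where $\lambda_k=k\lambda/(k+1)$. The divisor
$(k+1)\cA-L$ is nef.

For any $V$, the restriction of $\widetilde{V^\ord}$ to $Y_0$ is the space
$\operatorname{gr}V$ spanned by the initial Taylor forms at $x$, viewed as polynomials
in $z/\tau$. It has the same dimension as $V$. If $V\supset sR_1$, it contains
$\operatorname{gr}(s)\cdot\langle1,z_1/\tau,\dots,z_n/\tau\rangle$, so it defines a
birational map. In particular $\bA$ is large.

Let $\bB_m=(W^m)^\ord$, with divisor $\cB=\cB_m$. This system is $\lambda_k$-short, and
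its divisor on $Y$ is again $M$. Its filtration contains that of $\bA^m$, so
$0\leq\cB-\cA\leq DF$ by \eqref{vertical}. The coefficient of $Y_0$ in $\cB-\cA$ is
zero. Indeed, viewed as rational sections of a power of $L$, the elements of
$\widetilde{\bA^m}$ and of $\widetilde{\bB_m}$ both have minimal order $0$ along $Y_0$.

Theorem~\ref{fujita}, applied to the algebras $(\operatorname{gr}W^m)$ and $(W^m)$,
shows that $\cB_m^n(0)\to M^n$. Thus
\[
\kappa_m:=\sum_{i\neq0}\cB_m^n(i)\longrightarrow0\qquad(m\to\infty).
\]

Let $\eps\in(0,\frac1{2n})$ be rational. A suitable product $\bV=\bB_m^a\bA^b$ has
divisor
\[
\cM=(1-\eps)\cB+\eps\cA=\cA+[u],\qquad 0\leq u\leq D,\quad u_0=0.
\]
This system is large and $\lambda_k$-short. All the divisors involved are nef, so we
have the inequality of measures
\begin{equation}\label{mixed}
\cM^n-(1-\eps)^n\cB^n=\eps\cA\sum_{j=0}^{n-1}(1-\eps)^j\cB^j\cM^{n-1-j}
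\leq n\eps\,\cA\cM^{n-1}.
\end{equation}
In the rest of the proof, $K$ may depend on $k$ and $\eps$, but not on $m$. The measures
$\cB^n$ and $L\cM^{n-1}$ are both at most $K\cM^n$.

Let $g$ solve \eqref{green} with $\nu=\cB^n$, and put
\[
G=\frac{n\eps[u]+[g]}{1-n\eps},\qquad\text{so that}\qquad
(1-n\eps)(\cM+G)=\cM-n\eps\cA+[g].
\]
By \eqref{mixed}, condition \eqref{sweep} holds. Put $\cE=\cE_{\cM^{n-1}}(g,g)$. The
Cauchy--Schwarz inequality and Lemma~\ref{poincare} give
\[
\cE=\int g\,\cB^n\leq\kappa_m^{1/2}\Bigl(\int g^2\,\cB^n\Bigr)^{1/2}
\leq K\kappa_m^{1/2}\cE^{1/2}.
\]
Hence $\cE\leq K\kappa_m$. A second use of the lemma gives
$\int g\,L\cM^{n-1}\leq K\kappa_m^{1/2}$. Since $LM^{n-1}\leq D$, we obtain
\[
GL\cM^{n-1}\leq2n\eps D^2+K\kappa_m^{1/2}.
\]

The difference $\cM-\cA$ is effective and vertical, and both divisors are nef. So
$P(\cM)\geq P(\cA)$. We now apply Proposition~\ref{correspondence} with $\lambda_k$, and
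then Lemma~\ref{orth}. The right side of \eqref{bound} is at most
\[
\lambda+(n+1)(\sigma(x)-\lambda)
+\frac{O_{n,D}\bigl(\sqrt{\Psi-P(\cA_k)}+k^{-1}+\eps\bigr)+K\kappa_m^{1/2}}{A_k^n}.
\]
Let $m\to\infty$, then $\eps\to0$, then $k\to\infty$. By \eqref{convergence} the last
term tends to $0$. Finally let $\lambda\to\sigma(x)$. \qed

\section{Generic points, algebraic points and submanifolds}

\begin{proof}[Proof of Theorems~\ref{generic}, \ref{algebraic}(1) and \ref{manifold}]
Let $x$ be regular. Suppose that $d^*(x,v)\geq cH(v)^{-\beta}$ outside $Z$. Then
$\beta h_Z(x,t)\geq t+\log c$, and Theorem~\ref{upper} gives $\beta\geq1/\sigma(x)$.

Conversely, let $0<\lambda'<\lambda<\sigma(x)$. Let $Z$ be the base locus of a nonzero
space $R_k(\lambda)$. By Lemma~\ref{lower}, $d^*(x,v)\geq cH(v)^{-1/\lambda'}$ outside
$Z$. Thus $\beta_\ess(x)=1/\sigma(x)$.

If $x\notin Z$, a ball around $x$ misses $Z$, and the exceptional set can be omitted. So
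if $x$ lies on no proper $\Q$-subvariety, then $\beta(x)=1/\sigma(x)$ and
$h_\emptyset(x,t)/t\to\sigma(x)$.

It remains to apply Corollary~\ref{regular}. If $\Sigma$ is Zariski dense, then
$\sigma(\Sigma)=\sigma(X)$ by semicontinuity, and almost no point of $\Sigma$ lies on a
proper $\Q$-subvariety. This applies in particular to each component of $X(\R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{algebraic}(2)]
Let $\eta>0$ be small. By the definition of $\sigma(X)$ and Lemma~\ref{HN}(2), there is
a single $l$ such that $R_l(\sigma(X)-\eta)\neq0$ at every regular point. If
$k_0\geq l$, our point $x$ is not in the base locus of this space. So
$\beta(x)\leq1/(\sigma(X)-\eta)$.

For the other inequality, choose a regular point $x_0$ that lies on no proper
$\Q$-subvariety. At $x_0$, the proof of Theorem~\ref{upper} provides $\lambda$, $k$, a
system, a model and a divisor $G$ for which the right side of \eqref{bound} is at most
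$\sigma(X)+\eta$. The filtrations are defined over $\Q(x_0)\simeq\Q(X)$, and the model
can be chosen over the same field.

These data spread out over a dense open set $X^\circ\subset X$; the components of $F$
become defined on a finite \'etale cover. After shrinking $X^\circ$, every real point
$x\in X^\circ$ has a system built in the same way from the same space $V_k$. It also has
a real model and a divisor $G$ with the same intersection numbers.

Suppose that $x$ is regular and that $w_x=w_{x_0}$ on all $\Q$-subspaces of $R_k$. By
Lemma~\ref{HN}(2), the space $R_k(\lambda)$ at $x$ is $V_k$. The system at $x$ is then
$\lambda_k$-short. Proposition~\ref{correspondence} gives
$\beta(x)\geq1/(\sigma(X)+\eta)$.

Finally, $w_x(V)=w_{x_0}(V)$ holds if certain nonzero minors of the matrix
$(\partial^\alpha s)$ do not vanish at $x$. Here $s$ runs over a rational basis of $V$
and $|\alpha|\leq kD$. As $V\subset R_k$ varies, these minors stay in one
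finite-dimensional $\Q$-space of rational functions. So for $k_0$ large, the hypothesis
on $x$ implies that $x\in X^\circ$ and that none of them vanishes at $x$.
\end{proof}

\section{Some examples}

Write $S_k=w_x(R_k)/(k\dim R_k)$ for a general point $x$. Let $S=\lim S_k$ be the
constant used in \cite{MR}. Clearly $\sigma(X)\geq S$.

\subsection{Curves}

Let $n=1$. The orders of an adapted basis of $R_k$ are distinct, so
$\sigma(X)\geq D/2$. Let $x$ be algebraic, with a conjugate $x'\neq x$. Then
$w_x(V)=w_{x'}(V)$ for every rational $V$. A basis of $V_\C$ adapted to both points
shows that $w_x(V)+w_{x'}(V)\leq kD\dim V$. Hence $\sigma(x)=\sigma(X)=D/2$. The
exceptional sets are finite, and $d^*(x,\cdot)$ never vanishes. So $\beta(x)=2/D$ at
every irrational algebraic point, and at almost every point.

\subsection{A ruled surface}

The supremum over subspaces in $\sigma(X)$ is needed even for generic points. Let $X$ be
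the Hirzebruch surface of the polygon with vertices $(0,0)$, $(4,0)$, $(1,1)$, $(0,1)$.
Each $R_k$ is a translation invariant space of polynomials, spanned by monomials
$z_1^iz_2^j$. So $S$ is the mean of $i+j$ over the polygon, namely $9/5$. But
$V=\langle1,z_1,\dots,z_1^4\rangle\subset R_1$ gives $\sigma(X)\geq2$.

\subsection{Flag varieties}

Let $X$ be a flag variety of a simply connected semisimple $\Q$-group $\mathbf G$. By
Lemma~\ref{HN}(2), at a generic point each $R_k(\lambda)$ is stable under
$\mathbf G(\Q)$. This group is Zariski dense and $R_k$ is irreducible. So $R_k(\lambda)$
is $0$ or $R_k$, and $\sigma(X)=\sup S_k$. Products of short systems give
$S_{ak}\geq S_k$. Therefore
\[
\sigma(X)=S.
\]

\begin{proof}[Proof of Corollary~\ref{flag}]
Here $L=-K_X$. There are $B^{1+o(1)}$ rational points of height at most $B$ \cite{FMT}.
By the Borel--Cantelli lemma, the rational exponent is at most $1/n$ almost everywhere.

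The variety $X$ is K\"ahler--Einstein, hence K-polystable \cite{Ber}. The valuation
$\ord_x$ has log discrepancy $n$, so $S\leq n$ by the valuative criterion
\cite{Fuj,Li}. If $S=n$, this valuation induces a special test configuration with zero
Futaki invariant \cite[Theorem~4.1]{BX}. By polystability it is a product, so $\ord_x$
comes from a one-parameter subgroup of $\operatorname{Aut}X$. This subgroup fixes $x$
and acts on $T_x^*X$ with a single nonzero weight. The nilradical of the stabilizer of
$x$ in the semisimple group $\operatorname{Aut}^0X$ is isomorphic to $T_x^*X$. It is
therefore abelian, which means that $X$ is Hermitian symmetric. In all other cases
$1/\sigma(X)>1/n$.

Conversely, suppose that this nilradical is abelian. The Carnot--Carath\'eodory distance
for $\operatorname{Aut}^0X$ is then Riemannian, and the rational exponent is $1/n$
almost everywhere \cite[\S2.6]{dS}. The grading element acts on the initial forms of
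order $j$ in $R_k$ by $j-kn$, up to a global sign. Its trace is zero, so $S_k=n$.
\end{proof}

\subsubsection*{Flags in $\R^3$}

Let $X=\{p_0\ell_0+p_1\ell_1+p_2\ell_2=0\}\subset\PP^2\times\PP^2$, with
$L=\mathcal O(1,1)$. At the point $([1:0:0],[0:0:1])$, the variables $p_0,\ell_2$ have
order $0$ and the others have order $1$. The monomials of bidegree $(k,k)$ that are not
divisible by $p_0\ell_0$ form a basis of $R_k$, and their initial forms are independent.
Hence $\dim R_k=(k+1)^3$ and
\[
w_x(R_k)=\frac{4k}3\binom{k+2}2^2-\frac{4k-1}3\binom{k+1}2^2,\qquad
S_k=\frac43+\frac k{12(k+1)}.
\]
So almost every flag has $\beta(x)=12/17$. Sufficiently general algebraic flags have
exponent arbitrarily close to this value. The rational exponent is at most $2/3$ almost
everywhere.

\section{Conclusion}

We end with three questions.

\medskip\noindent\textbf{Degrees.}
In Proposition~\ref{correspondence} the degree of the approximant grows as the ball
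shrinks. How fast must it grow? What is the exponent when the discriminant is bounded by
a given power of the height? This problem interpolates between ours and the one for
rational points.

\medskip\noindent\textbf{Transcendental submanifolds.}
Is $\beta_\ess$ almost surely constant on every connected analytic submanifold, with no
assumption on its Zariski closure?

\medskip\noindent\textbf{The second term.}
What is the almost sure order of $h_\emptyset(x,t)-\sigma(X)t$? An answer would be the
analogue of Khintchine's theorem.

\end{document}
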